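\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cantor}{2^{\omega}}
\newcommand{\baire}{\omega^{\omega}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ET}{E_{\infty T}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\res}{\restriction}

\begin{document}

\title[On minimal covers and universality]{On minimal covers and universal countable Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the universal countable Borel equivalence relation has no immediate predecessor under Borel reducibility. Equivalently, there is no largest nonuniversal countable Borel equivalence relation. The universal treeable relation has no immediate predecessor either. In both cases, the Borel sets ordered by inclusion embed between the universal relation and any relation strictly below it. We also show that universality is a $\bS^1_2$-complete property. The proofs use a weakening of well-foundedness that resembles a way of weakening finiteness that was studied by Day and Marks.
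\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the top of the Borel reducibility order on countable Borel equivalence relations. Say that $G$ is a \emph{minimal cover} of $E$ if $E <_B G$ and no relation lies strictly between them. Thomas has pointed out how little is known about minimal covers (see the open problems in \cite{ScT}). We consider the most basic case: is the universal countable Borel equivalence relation $E_\infty$ a minimal cover of anything? Marks, Slaman and Steel \cite{MSS} proved that a disjoint union of two nonuniversal relations is nonuniversal. So this is the same as asking whether there is a \emph{largest} nonuniversal relation. Such a relation would give a dichotomy theorem characterizing universality. As far as we know this question has been open, and so has its analogue for the universal treeable relation $\ET$.

We answer both questions negatively (Corollary~\ref{cor:main}.(1) and (2)). If $G$ is $E_\infty$ or $\ET$ and $E <_B G$, then the Borel subsets of $\cantor$, ordered by inclusion, embed into the interval between $E$ and $G$. The same embedding exists inside the class of weakly universal relations (Corollary~\ref{cor:main}.(3)). Thomas \cite{T} had obtained continuum many weakly universal relations from Martin's conjecture. We also show that being universal, being weakly universal, and being universal treeable are $\bS^1_2$-complete properties (Theorem~\ref{thm:complexity}), and that there is an arithmetical universal relation to which $E_\infty$ has no $\Delta^1_1$ reduction (Corollary~\ref{cor:effective}).

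Adams and Kechris \cite{AK} embedded the Borel sets into the Borel reducibility order, and showed that reducibility between two varying relations is $\bS^1_2$-complete. Hjorth \cite{H} found continuum many treeable relations, and Conley and Miller \cite{CM} studied successors under measure reducibility. These results build particular relations and separate them using measures. They give no way to go above an arbitrary nonuniversal $E$, which might contain every countable Borel equivalence relation modulo a null set. The closest earlier work is Steifer's recent proof that Turing equivalence is not universal \cite{St}. He shows that the range of every countable-to-one Borel homomorphism from $\equiv_T$ to itself meets every Turing cone. We need such a statement with a treeable relation as the domain, and we prove one in Theorem~\ref{thm:cofinal}. It implies Steifer's theorem on ranges.

Our construction has a parallel in Day and Marks's work \cite{DM} on a question of Slaman and Steel. Instead of requiring an equivalence class to be finite, they require only that no function from a prescribed countable family produces an infinite sequence in it. They then observe that the general case reduces to that of computable functions, by mapping the relation into the Turing degrees. Our treatment of well-foundedness is similar. Given a tree $T$, we keep those classes of $G$ whose Turing degree computes no infinite branch of $T$. If $T$ is well-founded we have kept all of $G$. If it is not, then we have discarded a cone, and what remains is small by Theorem~\ref{thm:cofinal}. So a Borel restriction of $G$ can express a $\bP^1_1$ statement.

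The main construction is Theorem~\ref{thm:main}. Since being a Borel reduction is a $\bP^1_1$ property, we can build a relation $F$ which contains a copy of $G$ exactly if $F$ reduces to $E$. Then $F$ does not reduce to $E$, and so it is small. To get many such relations at once we use a form of Rosser's trick. Using $\bS^1_2$-completeness to rule out a dichotomy theorem is an idea of Todor\v{c}evi\'c and Vidny\'anszky \cite{TV}.

\subsection{Preliminaries}

For descriptive set theory see \cite{K}, and for countable Borel equivalence relations see \cite{DJK, JKL}. From now on, \emph{relation} means countable Borel equivalence relation. We write $E \leq_B F$ if $E$ is Borel reducible to $F$, and $E \leq^w_B F$ if there is a countable-to-one Borel homomorphism from $E$ to $F$. Note that $E \leq_B F$ implies $E \leq_B^w F$. We use $\preceq$ for either one of these two quasi-orders. A relation is \emph{universal} if it is $\leq_B$-above every relation, and \emph{weakly universal} if it is $\leq^w_B$-above every relation. We write $\Delta$ for equality on $\cantor$, and $\sqcup$ for disjoint union.

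The treeable relations are closed downward under $\leq_B$, include the orbit relations of free Borel actions of countable free groups, and have a $\leq_B$-greatest element $\ET$ \cite[Section 3]{JKL}. Every relation has an injective Borel homomorphism to $\equiv_T$. This is shown using transfinite jumps in the proof of \cite[Theorem 3.5]{DM}. It also follows from the embedding of every relation into the shift of $\F_2$ on $2^{\F_2}$ \cite{DJK}.

Say that a relation $G$ on $X$ is \emph{indecomposable} if for every $G$-invariant Borel function $\pi$ from $X$ to a standard Borel space, there is a $y$ so that $G \leq_B G \res \pi^{-1}(y)$. We will use the following theorem. Its first part is from \cite[Section 3]{MSS}, and its second part is from \cite[Theorem 1.10.(2)]{M}.

\begin{thm}[Marks--Slaman--Steel; Marks]\label{thm:indec}
$E_\infty$ and $\ET$ are indecomposable.
\end{thm}

Suppose $G$ is indecomposable, $g$ witnesses $G \preceq F$, and $\pi$ is an $F$-invariant Borel function. Applying the definition to $\pi \circ g$ gives a $y$ so that $G \preceq F \res \pi^{-1}(y)$. In particular, $G \preceq F_0 \sqcup F_1$ implies $G \preceq F_0$ or $G \preceq F_1$.

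A \emph{Borel family} of relations in a standard Borel space $Z$ is a family $(F_a)_{a \in A}$, indexed by a standard Borel space, where each $F_a$ is a relation on a Borel subset of $Z$ and $\{(a,z,z') \colon z \mathrel{F_a} z'\}$ is Borel. The next lemma is a standard computation.

\begin{lemma}\label{lem:codes}
Let $Z$ and $Z'$ be standard Borel spaces, where $Z' \subseteq \cantor$. There is a $\bP^1_1$ set $D \subseteq \baire$ and a list $(\varphi_y)_{y \in D}$ of all Borel functions from $Z$ to $\cantor$ with the following property. If $(F_a)$ and $(F'_a)$ are Borel families of relations in $Z$ and $Z'$, then
\[\{(a,y) \colon y \in D \text{ and $\varphi_y$, restricted to the domain of $F_a$, witnesses $F_a \preceq F'_a$}\}\]
is $\bP^1_1$.
\end{lemma}
\begin{proof}
Code Borel subsets of $Z \times \omega$ as in \cite[Theorem 35.5]{K}. This gives $D$, the functions $\varphi_y$, and a $\bS^1_1$ condition on $(y,z,u)$ which for $y \in D$ is equivalent to $\varphi_y(z) = u$. Being a reduction or a homomorphism says that whenever $\varphi_y(z) = u$ and $\varphi_y(z') = u'$, a certain Borel condition holds of $(a,z,z',u,u')$. This is $\bP^1_1$. Being countable-to-one on the domain of $F_a$ is also $\bP^1_1$, since the set of points at which an analytic set has an uncountable section is analytic \cite[Theorem 29.19]{K}.
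\end{proof}

\section{Homomorphisms from profinite actions to Turing equivalence}

In this section we find, for each real, a treeable relation whose countable-to-one homomorphisms to $\equiv_T$ must all compute that real somewhere.

Let $\Gamma \leq \SL_2(\Z)$ be generated by
$a = \left(\begin{smallmatrix} 1 & 2 \\ 0 & 1 \end{smallmatrix}\right)$ and
$b = \left(\begin{smallmatrix} 1 & 0 \\ 2 & 1 \end{smallmatrix}\right)$.
This is a free group of rank two, it has finite index in $\SL_2(\Z)$, and it maps onto $\SL_2(\Z/m\Z)$ for every odd $m$. Let $p_0 < p_1 < \cdots$ list the primes that are at least $5$, and let $Y_n = \SL_2(\Z/p_n\Z)$. So $|Y_n| \geq 120$.

\begin{defn}
For infinite $z \subseteq \omega$, let $K_z = \prod_{n \in z} Y_n$, with Haar probability measure $\mu$. Let $R_z$ be the orbit relation of the left translation action of $\Gamma$ on $K_z$.
\end{defn}

A nonidentity element of $\Gamma$ is nontrivial modulo all large primes. So this action is free, and hence $R_z \leq_B \ET$.

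By Selberg's theorem, the Cayley graphs of the groups $\SL_2(\Z/m\Z)$ for odd $m$, with respect to $\{a^{\pm 1}, b^{\pm 1}\}$, form an expander family (see \cite[Chapter 4]{L}). Every finite product of distinct $Y_n$ is one of these groups, and the functions depending on finitely many coordinates are dense in $L^2(K_z)$. So the lazy random walk operator has norm bounded away from $1$ on the functions of mean zero in $L^2(K_z)$, uniformly in $z$. Taking a high power of it, we can fix a finite list $s_1, \ldots, s_k \in \Gamma$, possibly with repetitions, so that the operator $P\phi(x) = \frac{1}{k} \sum_i \phi(s_i x)$ satisfies
\begin{equation}\label{eq:gap}
\Bigl\| P\phi - \int \phi \, d\mu \Bigr\|_2 \leq \frac{1}{32} \|\phi\|_2
\end{equation}
for every infinite $z$ and every $\phi \in L^2(K_z)$.

For Borel $A \subseteq K_z$, let $N(A)$ be the set of $x$ such that $s_i x \in A$ for at least $k/4$ values of $i$. If $\mu(A) \leq 1/8$, then $P1_A - \mu(A) \geq 1/8$ on $N(A)$. So by \eqref{eq:gap} and Chebyshev's inequality,
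\begin{equation}\label{eq:contract}
\mu(A) \leq 1/8 \implies \mu(N(A)) \leq \mu(A)/16.
\end{equation}

\begin{thm}\label{thm:cofinal}
Suppose $z \subseteq \omega$ is infinite and $f$ is a countable-to-one Borel homomorphism from $R_z$ to $\equiv_T$. Then for a positive measure set of $x \in K_z$, the set $z$ is c.e.\ in $f(x)$.
\end{thm}

The difficulty is that $f$ need not be uniform. A single program computes $f(s_i x)$ from $f(x)$ only for most $x$, and errors accumulate when these programs are composed. Day and Marks's theorem that every relation is almost everywhere hyper-$(f_i)$-finite \cite[Theorem 3.8]{DM} suggests that we should not try to compute infinitely many values $f(\gamma x)$ without error. Instead we tolerate the errors and remove them by iterated majority votes, as in von Neumann's work on unreliable circuits and Pippenger's version of it using expanders \cite{vN, P}. What we vote on is whether $K_z$ has an almost equivariant map to $Y_n$. The fact that such maps detect the finite factors of an action with spectral gap is familiar from work of Ab\'ert and Elek \cite{AE} and of Ioana \cite{I}.

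\begin{proof}
By Lusin--Novikov uniformization, there is a Borel $r \colon K_z \to \omega$ that is injective on each fiber of $f$. Replacing $f(x)$ with the concatenation $0^{r(x)} 1 f(x)$ does not change its Turing degree, so we may assume that $f$ is injective. Then $f^{-1}$ is Borel. Since Borel subsets of $\cantor$ are approximated in $f_* \mu$-measure by clopen sets, we have:
\begin{itemize}
\item[($*$)] If $u$ is a Borel function from $K_z$ to a countable set and $\epsilon > 0$, then there is a function $v$ on $\cantor$, depending on only finitely many bits, so that $v(f(x)) = u(x)$ outside a set of measure less than $\epsilon$.
\end{itemize}
Apply ($*$) to the function sending $x$ to the least tuple of indices of Turing reductions from $f(x)$ to $f(s_1 x), \ldots, f(s_k x)$. We obtain Turing functionals $\Psi_1, \ldots, \Psi_k$ and a Borel set $B$ with $\mu(B) \leq 1/16$ so that
\begin{equation}\label{eq:psi}
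\Psi_i(f(x)) = f(s_i x) \quad \text{for all $x \notin B$ and $i \leq k$.}
\end{equation}
Let $C_0 = B$ and $C_{j+1} = B \cup N(C_j)$. These sets are increasing, and $\mu(C_j) \leq 1/8$ by \eqref{eq:contract} and induction. Hence $C = \bigcup_j C_j$ satisfies
\[B \subseteq C, \qquad N(C) \subseteq C, \qquad \mu(C) \leq 1/8.\]

A \emph{test} is a pair $\tau = (n, \ell)$, where $n \in \omega$ and $\ell \colon \cantor \to Y_n$ depends on only finitely many bits. We regard $\ell$ as a finite table. For each test we define open sets $O_{\tau,j} \subseteq \cantor$, each given by a c.e.\ set of strings, uniformly in $\tau$ and $j$.
\begin{itemize}
\item $y \in O_{\tau,0}$ if for more than $k/2$ values of $i$, the computation $\Psi_i(y)$ converges on all the bits read by $\ell$, and $\ell(\Psi_i(y)) = s_i \ell(y)$.
\item $y \in O_{\tau,j+1}$ if for more than $k/2$ values of $i$, the computation $\Psi_i(y)$ produces an initial segment belonging to the set of strings that gives $O_{\tau,j}$.
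\end{itemize}
Say that $\tau$ is \emph{negative} if $n \notin z$. Say that it is \emph{positive} if $n \in z$ and $\ell(f(x)) = x_n$ outside a set of measure at most $1/16$. By ($*$), every $n \in z$ occurs in some positive test. For positive and negative tests we define the sets on which the vote is wrong:
\[D_{\tau,j} = \begin{cases}
\{x \notin C \colon f(x) \notin O_{\tau,j}\} & \text{if $\tau$ is positive,}\\
\{x \notin C \colon f(x) \in O_{\tau,j}\} & \text{if $\tau$ is negative.}
\end{cases}\]

\begin{claim1}
$\mu(D_{\tau,0}) \leq 1/8$.
\end{claim1}
\begin{proof}
Let $L = \ell \circ f$. Suppose first that $\tau$ is positive, and let $A = \{x \colon L(x) \neq x_n\}$. If $x \notin B \cup A \cup N(A)$, then for more than $3k/4$ values of $i$ we have $L(s_i x) = s_i x_n = s_i L(x)$. So $f(x) \in O_{\tau,0}$ by \eqref{eq:psi}. Thus $D_{\tau,0} \subseteq A \cup N(A)$, which has measure at most $1/16 + 1/256$.

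Now suppose $\tau$ is negative. Then $K_z \times Y_n = K_{z \cup \{n\}}$, so \eqref{eq:gap} holds on this space. The graph $H$ of $L$ is a subset of it of measure $m = 1/|Y_n|$. Let
\[\rho = \frac{1}{k} \sum_i \mu(\{x \colon L(s_i x) = s_i L(x)\}).\]
Then $m\rho = \langle P1_H, 1_H \rangle \leq m^2 + m/32$, and so $\rho \leq 1/120 + 1/32$. By \eqref{eq:psi}, each $x \in D_{\tau,0}$ satisfies $L(s_i x) = s_i L(x)$ for more than half of the $i$. Hence $\mu(D_{\tau,0}) \leq 2\rho < 1/8$.
\end{proof}

\begin{claim2}
$D_{\tau,j+1} \subseteq N(D_{\tau,j})$.
\end{claim2}
\begin{proof}
Let $x \in D_{\tau,j+1}$. Since $x \notin B$, \eqref{eq:psi} shows that $f(x) \in O_{\tau,j+1}$ if and only if $f(s_i x) \in O_{\tau,j}$ for more than $k/2$ values of $i$. So whether $\tau$ is positive or negative, $s_i x \in C \cup D_{\tau,j}$ for at least $k/2$ values of $i$. Since $x \notin N(C)$, fewer than $k/4$ of these have $s_i x \in C$.
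\end{proof}

By the two claims and \eqref{eq:contract}, $\mu(D_{\tau,j}) \leq 16^{-j}/8$. Let $\tau_q = (n_q, \ell_q)$, for $q \in \omega$, be a computable list of all tests. Suppose $x$ is not in $C$, and is not in $D_{\tau_q,q}$ for any $q$ such that $\tau_q$ is positive or negative. This excludes a set of measure at most $1/8 + \sum_q 16^{-q}/8 < 1$. For such $x$,
\[z = \{n_q \colon f(x) \in O_{\tau_q,q}\}.\]
Indeed, no negative test contributes to the right hand side, and every positive test does. This set is c.e.\ in $f(x)$.
\end{proof}

\begin{cor}\label{cor:small}
Suppose $E$ has a countable-to-one Borel homomorphism to $\equiv_T$ whose range is disjoint from a Turing cone. Then $\ET \nleq^w_B E$.
\end{cor}
\begin{proof}
Suppose no value of the homomorphism computes $u \in \cantor$. Let $z$ be the set of codes of finite initial segments of $u$. Any real in which $z$ is c.e.\ computes $u$. So $R_z \nleq^w_B E$ by Theorem~\ref{thm:cofinal}, while $R_z \leq_B \ET$.
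\end{proof}

\section{Recursively well-founded trees}

Fix a relation $G$ on a standard Borel space $X$, and an injective Borel homomorphism $h$ from $G$ to $\equiv_T$. All trees are subtrees of $\omega^{<\omega}$. The following notion stands to well-foundedness as the recursive finiteness of \cite{DM} stands to finiteness.

\begin{defn}\label{defn:rwf}
A tree $T$ is \emph{recursively well-founded at} $x \in X$ if $h(x)$ computes no infinite branch of $T$. Let $X_T$ be the set of such $x$. Suppose $W$ is a standard Borel space and $\mathbf{T} = (T_w)_{w \in W}$ is a Borel family of trees. Then $G[\mathbf{T}]$ is the relation on $\{(w,x) \colon x \in X_{T_w}\}$ in which $(w,x)$ is equivalent to $(w',x')$ if $w = w'$ and $x \mathrel{G} x'$.
\end{defn}

Each $X_T$ is $G$-invariant. The condition $x \in X_T$ is arithmetical in $T$ and $h(x)$, so $G[\mathbf{T}]$ is a countable Borel equivalence relation, and it is uniformly Borel in any parameters on which $\mathbf{T}$ depends in a Borel way. Clearly $G[\mathbf{T}] \leq_B G \times \Delta$.

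\begin{lemma}\label{lem:dichotomy}
Let $\mathbf{T} = (T_w)_{w \in W}$ be a Borel family of trees.
\begin{enumerate}
\item If some $T_w$ is well-founded, then $G \leq_B G[\mathbf{T}]$.
\item If every $T_w$ is ill-founded, then $\ET \nleq^w_B G[\mathbf{T}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $T_w$ is well-founded then $X_{T_w} = X$, which proves (1). For (2), suppose $\ET \leq^w_B G[\mathbf{T}]$. The projection to $W$ is invariant, so by Theorem~\ref{thm:indec} there is a $w$ with $\ET \leq^w_B G \res X_{T_w}$. If $T_w$ has an infinite branch, then $h[X_{T_w}]$ is disjoint from the cone above that branch. This contradicts Corollary~\ref{cor:small}.
\end{proof}

Note that in (2) we never have to choose branches of the trees $T_w$ in a Borel way, which would be impossible in general. This is why the lemma reaches the second level of the projective hierarchy.

By Lemma~\ref{lem:codes}, for any Borel family $(F^c)$ and any fixed $G$, the set $\{c \colon G \preceq F^c\}$ is $\bS^1_2$. This bound is optimal.

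\begin{thm}\label{thm:complexity}
Let $S \subseteq \baire$ be $\bS^1_2$.
\begin{enumerate}
\item There is a Borel family $(F^c)_{c \in \baire}$ of relations so that $F^c$ is universal if $c \in S$, and $F^c$ is not even weakly universal if $c \notin S$.
\item There is a Borel family $(F^c)_{c \in \baire}$ of treeable relations so that $F^c$ is universal treeable if and only if $c \in S$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose a Borel family of trees $(T_{c,w})_{c,w \in \baire}$ so that $c \in S$ if and only if some $T_{c,w}$ is well-founded. Let $F^c = G[(T_{c,w})_{w \in \baire}]$, where $G = E_\infty$ for (1) and $G = \ET$ for (2). Now apply Lemma~\ref{lem:dichotomy}.
\end{proof}

\begin{cor}\label{cor:effective}
There is an arithmetical universal countable Borel equivalence relation to which the shift of $\F_2$ on $2^{\F_2}$ has no $\Delta^1_1$ reduction.
\end{cor}
\begin{proof}
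Let $G$ be this shift, which is universal \cite{DJK}, and let $h$ be a computable identification of $2^{\F_2}$ with $\cantor$. Let $S \subseteq \omega$ be $\Sigma^1_2$ but not $\Pi^1_1$. Choose trees $T_{e,w}$, uniformly computable from $e \in \omega$ and $w \in \baire$, so that $e \in S$ if and only if some $T_{e,w}$ is well-founded. The relations $F^e = G[(T_{e,w})_w]$ are uniformly arithmetical, and $F^e$ is universal exactly when $e \in S$. The $\Delta^1_1$ functions have a $\Pi^1_1$ set of integer codes \cite[4D.2]{Mo}. So by the computation in Lemma~\ref{lem:codes}, the set of $e$ for which $G$ has a $\Delta^1_1$ reduction to $F^e$ is $\Pi^1_1$. It is contained in $S$, and hence is a proper subset of $S$.
\end{proof}

Theorem~\ref{thm:complexity} already shows that there is no largest nonuniversal relation $E$. If there were, then in (1) the complement of $S$ would be $\{c \colon F^c \leq_B E\}$, and so every $\bP^1_2$ set would be $\bS^1_2$. In the next section we turn this into a direct construction, which gives much more.

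\section{A self-referential construction}

We would like to build relations $F_t$, for $t \in \cantor$, so that no $F_t$ reduces to the disjoint union of $E$ and all the others. The natural attempt is to put a copy of $G$ into $F_t$ whenever there is such a reduction. This fails, since two of the $F_t$ could each contain a copy of $G$ because of the other. We avoid the problem by responding to only one reduction, chosen by $\bP^1_1$ uniformization.

\begin{thm}\label{thm:main}
Let $\preceq$ be either $\leq_B$ or $\leq^w_B$. Suppose $G$ is indecomposable and $\ET \leq^w_B G$. Suppose $E$ is a countable Borel equivalence relation and $G \npreceq E$. Then there is a countable Borel equivalence relation $F$ and an $F$-invariant Borel function $\pi$ into $\cantor$ so that, writing $F_A = F \res \pi^{-1}(A)$,
\begin{enumerate}
\item $F \leq_B G \times \Delta$,
\item $\ET \nleq^w_B F$, and
\item for every $t \in \cantor$, $F_{\{t\}} \npreceq E \sqcup F_{\cantor \setminus \{t\}}$.
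\end{enumerate}
\end{thm}
\begin{proof}
Let $G$ live on $X$, and fix $h$ as in the previous section. Let $W = \cantor \times \baire$. Let $V \subseteq \baire \times \baire \times W$ be a $\bP^1_1$ set whose sections $V_c$ list all $\bP^1_1$ subsets of $\baire \times W$. Its diagonal is $\bP^1_1$, so there is a Borel family of trees $T_{c,t,y}$, indexed by $c \in \baire$ and $(t,y) \in W$, so that
\begin{equation}\label{eq:diag}
T_{c,t,y} \text{ is well-founded} \iff (c,(t,y)) \in V_c.
\end{equation}
For each $c$, let $F^c = G[(T_{c,t,y})_{(t,y) \in W}]$. This is a relation on a Borel subset of $Z = W \times X$. For Borel $A \subseteq \cantor$, let $F^c_A$ be its restriction to the points $(t,y,x)$ with $t \in A$. Note that $F^c_A$ is itself of the form $G[\mathbf{T}]$, for the family of trees indexed by $A \times \baire$.

Identify the disjoint union of the space of $E$ and $Z$ with a Borel subset of $\cantor$. The relations $F^c_{\{t\}}$ and $E \sqcup F^c_{\cantor \setminus \{t\}}$ form Borel families indexed by $(c,t)$. So by Lemma~\ref{lem:codes}, the set
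\[Q = \bigl\{(c,(t,y)) \colon y \in D \text{ and $\varphi_y$ witnesses } F^c_{\{t\}} \preceq E \sqcup F^c_{\cantor \setminus \{t\}}\bigr\}\]
is $\bP^1_1$. By Kond\^o's theorem \cite[Theorem 36.14]{K}, there is a $\bP^1_1$ set $Q^* \subseteq Q$ so that for every $c$, if the section $Q_c$ is nonempty, then $Q^*_c$ has exactly one element. Choose $c$ so that $V_c = Q^*$. By \eqref{eq:diag},
\begin{equation}\label{eq:fixed}
T_{c,t,y} \text{ is well-founded} \iff (t,y) \in Q^*_c.
\end{equation}
There is no circularity here, since the whole family $(F^c)$ was defined before $Q$. Let $F = F^c$ and $\pi(t,y,x) = t$. Then (1) holds.

We claim that $Q_c$ is empty. Suppose not, and let $(t,y)$ be the unique element of $Q^*_c$. By \eqref{eq:fixed}, $T_{c,t,y}$ is well-founded, so $G \leq_B F_{\{t\}}$ by Lemma~\ref{lem:dichotomy}.(1). Since $(t,y) \in Q_c$, it follows that
\[G \preceq E \sqcup F_{\cantor \setminus \{t\}}.\]
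Since $G$ is indecomposable and $G \npreceq E$, we have $G \preceq F_{\cantor \setminus \{t\}}$, and hence $\ET \leq^w_B F_{\cantor \setminus \{t\}}$. But by \eqref{eq:fixed}, $T_{c,t',y'}$ is ill-founded whenever $t' \neq t$. This contradicts Lemma~\ref{lem:dichotomy}.(2), and proves the claim.

A Borel function on the domain of $F_{\{t\}}$ extends to a Borel function on $Z$, which is some $\varphi_y$. So the emptiness of $Q_c$ is exactly (3). By \eqref{eq:fixed} it also implies that every $T_{c,t,y}$ is ill-founded, and so (2) follows from Lemma~\ref{lem:dichotomy}.(2).
\end{proof}

\begin{cor}\label{cor:interval}
Let $\preceq$, $G$ and $E$ be as in Theorem~\ref{thm:main}. Suppose also that $G \times \Delta \leq_B G$ and $E \preceq G$. Then there are relations $E_A$, for Borel $A \subseteq \cantor$, so that $E_\emptyset = E$, each $E_A$ is strictly $\preceq$-below $G$, and
\[E_A \preceq E_B \iff A \subseteq B.\]
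\end{cor}
\begin{proof}
Let $E_A = E \sqcup F_A$. Then $E_A \preceq G \sqcup (G \times \Delta) \leq_B G \times \Delta \leq_B G$. Since $G$ is indecomposable, $G \npreceq E_A$ follows from $G \npreceq E$ and Theorem~\ref{thm:main}.(2). If $A \subseteq B$, then the inclusion map reduces $E_A$ to $E_B$. If $t \in A \setminus B$, then $E_A \preceq E_B$ would imply $F_{\{t\}} \preceq E \sqcup F_{\cantor \setminus \{t\}}$, contradicting Theorem~\ref{thm:main}.(3).
\end{proof}

We can now prove the results stated in the introduction.

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item $E_\infty$ is not a minimal cover. If $E$ is any nonuniversal countable Borel equivalence relation, then the Borel subsets of $\cantor$ under inclusion embed into the nonuniversal relations $\leq_B$-above $E$.
\item $\ET$ is not a minimal cover. If $E$ is treeable but not universal treeable, then the same partial order embeds into the treeable relations that are $\leq_B$-above $E$ and are not universal treeable.
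\item The same partial order embeds into the weakly universal, nonuniversal relations, ordered by $\leq_B$.
\item There is no $\leq^w_B$-maximal relation among those that are not weakly universal.
\item $E_\infty$ is the least upper bound under $\leq_B$ of the relations $F$ such that $\ET \nleq^w_B F$.
\end{enumerate}
\end{cor}
\begin{proof}
Both $E_\infty$ and $\ET$ are indecomposable by Theorem~\ref{thm:indec}. Each is $\leq_B$-above its product with $\Delta$ and above $\ET$, by its universal property. So (1) and (2) follow from Corollary~\ref{cor:interval} for $\leq_B$, and (4) follows from Corollary~\ref{cor:interval} for $\leq^w_B$ with $G = E_\infty$. For (3), apply (1) to Turing equivalence, which is weakly universal and is not universal \cite{St}. For (5), if $E$ is not universal, then Theorem~\ref{thm:main} with $G = E_\infty$ gives an $F$ with $\ET \nleq^w_B F$ and $F \nleq_B E$.
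\end{proof}

\section{Open questions}

Our results show that certain relations are not minimal covers. They do not show that any relation fails to have one, and so we do not settle the following problem of Thomas.

\begin{question}[\cite{ScT}]
Is there a nonuniversal countable Borel equivalence relation which has no minimal cover?
\end{question}

Indecomposability lets us control smooth disjoint unions of small relations, but it says nothing about increasing unions.

\begin{question}
Suppose $E_0 \subseteq E_1 \subseteq \cdots$ are countable Borel equivalence relations and $\ET \leq^w_B \bigcup_n E_n$. Must $\ET \leq^w_B E_n$ for some $n$?
\end{question}

Finally, Day and Marks ask whether every countable Borel equivalence relation is hyper-Borel-finite. The relations in Corollary~\ref{cor:small} are a natural test case.

\begin{question}
Suppose $E$ has a countable-to-one Borel homomorphism to $\equiv_T$ whose range is disjoint from a Turing cone. Is $E$ hyper-Borel-finite?
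\end{question}

\end{document}
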